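\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\epsilon}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Green functions and smooth distances without connectivity]
{Green functions and smooth distances without connectivity and in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feneuil, Li and Mayboroda proved that the boundary of a 1-sided chord-arc
domain is uniformly rectifiable exactly when $\nabla\ln(G/D_\beta)$ satisfies a
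Carleson estimate, where $G$ is the Green function of a Dahlberg--Kenig--Pipher
operator and $D_\beta$ is the regularized distance. We show that this estimate
forces uniform rectifiability without Harnack chains. Once the pole is allowed
to move, it characterizes uniform rectifiability in every corkscrew open set
with Ahlfors regular boundary. We also obtain the characterization for
boundaries of any dimension $d<n-1$, for every exponent except the magic one,
$\beta=n-d-2$. Finally, we prove the flatness statement conjectured by David and
Mayboroda: if $\beta\ne n-d-2$ and $\diver(D_\beta^{d+1-n}\nabla D_\beta)=0$ off
the support of an Ahlfors regular measure, then the measure is flat.
\end{abstract}

\maketitle

\noindent{\bf Key words:} uniform rectifiability, Green function, regularized
distance, Dahlberg--Kenig--Pipher condition, higher codimension.

\tableofcontents

\section{Introduction}

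\subsection{Motivation and earlier results}
Near a flat boundary, the Green function $G$ looks like the distance to the
boundary. David and Mayboroda \cite{DM} turned this into a test for uniform
rectifiability, by comparing $G$ in a weak sense with a regularized distance
$D_\beta$. Feneuil, Li and Mayboroda \cite[Theorem 1.12]{FLM} found the
quantitative form: in a 1-sided chord-arc domain, and for operators with a weak
Dahlberg--Kenig--Pipher (DKP) condition, uniform rectifiability is equivalent to
a Carleson estimate on $\nabla\ln(G/D_\beta)$. We remove two restrictions from
that theorem.

The first is connectivity. The converse in \cite{FLM} goes through \cite{HMMTZ}
and the existence of exterior corkscrew points, so it depends on Harnack chains.
It is conjectured in \cite[Section 1.2]{FLM} that the estimate fails whenever
the boundary is not uniformly rectifiable. The free boundary results without
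connectivity in \cite{AGMT,CHM} require an $L^1$ Carleson condition on the
oscillation of the coefficients, which is stronger than the DKP condition.

The second is the dimension $d$ of the boundary. For $d<n-1$, the Carleson
estimate on uniformly rectifiable sets is proved in \cite{DFM}, where the
converse is left open. The converse is false for the magic exponent
$\beta=n-d-2$, since $D_\beta$ is then a solution for every Ahlfors regular set
\cite{DEM}. For the other exponents, \cite{DM} proves a converse conditionally
on a rigidity statement called $\Upsilon_{\rm flat}$; see \cite{P} for partial
progress on it. Feneuil and Li \cite{FL} went around this obstacle by using a
different quantity, $\nabla|\nabla G|$, and still assume Harnack chains when
$d=n-1$.

\subsection{Statements of the main results}
Let $\Omega\subset\R^n$ be open, not necessarily connected, and let $0<d<n$. We
assume that $E=\partial\Omega$ is the support of a $d$-Ahlfors regular measure
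$\sigma$:
\begin{equation}\label{AR}
C_0^{-1}r^d\le\sigma(B(x,r))\le C_0r^d\qquad\text{for }x\in E,\ 0<r<\diam E.
\end{equation}
We also assume the \emph{corkscrew condition}: for the same $x$ and $r$, the set
$\Omega\cap B(x,r)$ contains a ball of radius $r/C_0$. This is automatic when
$\Omega=\R^n\setminus E$, hence when $d<n-1$. Put $\delta(X)=\dist(X,E)$, fix
$\beta>0$, and set
\[
D(X)=D_\beta(X)=\Big(\int|X-y|^{-d-\beta}d\sigma(y)\Big)^{-1/\beta},
\qquad L=-\diver(D^{d+1-n}A\nabla),
\]
where $A$ is a real, bounded, uniformly elliptic matrix function. We have
$D\approx\delta$ as long as $\delta\lesssim\diam E$. We write $f\in CM$ if
\[
\int_{\Omega\cap B(x,r)}|f|^2\delta^{d-n}dX\le Cr^d
\qquad\text{for }x\in E,\ 0<r<\diam E,
\]
and we call a subset of $\Omega$ a \emph{Carleson set} if its indicator function
is in $CM$. The \emph{weak DKP condition} of \cite{FLM} asks that
$A=\mathcal B+\mathcal C$ with $\delta|\nabla\mathcal B|+|\mathcal C|\in CM$.

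The estimate under study, for a ball $B$ centered on $E$ of radius less than
$\diam E$, is
\begin{equation}\label{est}
\int_{\Omega\cap B}\Big|\frac{\nabla u}{u}-\frac{\nabla D}{D}\Big|^2
D^{d+2-n}dX\le C\sigma(B).
\end{equation}
To localize it, let $B_X=B(X,\delta(X)/4)$ and
\[
\gamma(u,X)=\delta(X)\Big(\fint_{B_X}|\nabla\ln(u/D)|^2\Big)^{1/2}.
\]
Let $\gamma_G(X)$ be the infimum of $\gamma(G^Y,X)$ over the Green functions of
$L$ whose pole $Y$ lies in the component of $X$ and satisfies
$|X-Y|>\delta(X)/2$. Let $\gamma_L(X)$ be the infimum of $\gamma(u,X)$ over all
positive solutions of $Lu=0$ near $\overline{B_X}$. By the Caccioppoli and
Harnack inequalities, $\gamma_L\le\gamma_G\le C$.

\begin{theorem}\label{Main1}
Let $\Omega$ be as above, with $d\le n-1$ and $\beta\ne n-d-2$. If $d=n-1$,
assume that $A$ satisfies the weak DKP condition. If $d<n-1$, assume that $A=I$
and that $E$ is unbounded. The following are equivalent:
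\begin{enumerate}
\item[(i)] $d$ is an integer and $E$ is uniformly rectifiable;
\item[(ii)] $\gamma_G\in CM$;
\item[(iii)] $\{\gamma_L>\eta\}$ is a Carleson set for every $\eta>0$.
\end{enumerate}
If $\Omega$ is connected, each of the next two conditions implies {\rm(i)}:
\begin{enumerate}
\item[(iv)] \eqref{est} holds, with a uniform constant, for every $B$ and every
positive solution $u$ in $\Omega\cap2B$ that vanishes on $E\cap2B$;
\item[(v)] for some $Y\in\Omega$, \eqref{est} holds for $u=G^Y$, with a uniform
constant, for every $B$ such that $Y\notin2B$.
\end{enumerate}
All five conditions are equivalent if $d<n-1$, or if $\Omega$ satisfies the
Harnack chain condition.
\end{theorem}

The restriction on $\beta$ is empty when $d\ge n-2$. It is necessary otherwise,
because $\gamma_L\equiv0$ in the magic case. Without Harnack chains, (i) does
not imply (iv), by the example in \cite[Section 10]{FLM}. Condition (ii) is the
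substitute that remains valid.

The converse needs much less from the coefficients. Let $\osc A(X)$ be the
infimum of $\fint_{B_X}|A-A_0|$ over constant matrices $A_0$ if $d=n-1$, and let
$\osc A(X)=\fint_{B_X}|A-I|$ otherwise.

\begin{theorem}\label{Main2}
Let $\Omega$ be as above, with $0<d<n$ and $\beta\ne n-d-2$. If
$\{\gamma_L+\osc A>\eta\}$ is a Carleson set for every $\eta>0$, then $d$ is an
integer and $E$ is uniformly rectifiable.
\end{theorem}

A measure is \emph{flat} if it is a positive multiple of Lebesgue measure on an
affine $d$-plane.

\begin{theorem}\label{Main3}
Let $0<d<n$ and $\beta\ne n-d-2$, and let $\sigma$ be $d$-Ahlfors regular with
unbounded support $E$. If $\diver(D^{d+1-n}\nabla D)=0$ in $\R^n\setminus E$,
then $d$ is an integer and $\sigma$ is flat.
\end{theorem}

This proves $\Upsilon_{\rm flat}$ for every $d<n-1$ and every non-magic
exponent. When $d=n-1$ and the equation is known only on one side of $E$,
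Theorem \ref{Main2} gives uniform rectifiability, but we do not prove flatness.

\subsection{Main steps of the proof of the converse}
By compactness, as in \cite{DM}, one is led to measures for which $D$ is an
exact solution.

\smallskip\noindent{\bf Step 1: A maximum principle.}
The function $|\nabla D|^2$ solves an elliptic equation whose right-hand side
has a sign, because it is a multiple of the mean square distance from $\sigma$
to a hyperplane. It follows that $\sigma$ is nearly flat wherever $|\nabla D|$
is nearly extremal.

\smallskip\noindent{\bf Step 2: Flatness propagates to smaller scales.}
We linearize at a flat measure and prove a Liouville theorem, in the spirit of
Simon's scaling method \cite{S}. For $d=n-1$ and $\beta=1$ the linearized
problem can have an infinite dimensional kernel, which we rule out at second
order.

\smallskip\noindent{\bf Step 3: Packing.}
Flatness is thus reached in a bounded number of generations, and it can only be
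lost at a cube where $D$ is far from being a solution. This gives Theorem
\ref{Main2}.

\subsection{Organisation of the paper}
Section \ref{Smisc} sets the notation. Section \ref{Sdirect} deduces Theorem
\ref{Main1} from Theorem \ref{Main2}. Step 1 is Section \ref{Smodel}, Step 2
occupies Sections \ref{Slin} and \ref{Sreg}, and Step 3 is Section \ref{Sconv}.
Theorem \ref{Main3} is proved in Section \ref{Srigid}.

\section{Miscellaneous}\label{Smisc}

\subsection{Notation}
Throughout the paper,
\begin{gather*}
k=n-d-1,\qquad s=d+\beta,\qquad q=\beta+2,\qquad m=\beta+1-k,\\
\kappa=m+2,\qquad a=q-\frac\kappa2=\frac{\beta+1+k}{2}.
\end{gather*}
Our assumption on $\beta$ says that $m\ne0$. We set $P=|\nabla D|^2$,
$K_i(X)=|X|^{-s-i}$ and $R_i=K_i*\sigma$. Thus $R_0=D^{-\beta}$ and
\begin{equation}\label{K}
\nabla K_i=-(s+i)XK_{i+2},\qquad \Delta K_i=(s+i)(m+i)K_{i+2}.
\end{equation}
When $d$ is an integer, we write points of $\R^d\times\R^{k+1}$ as $X=(x,z)$ or
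$y=(y',y'')$, and $z=te$ with $t=|z|$. We abbreviate $B(0,\rho)$ to $B_\rho$.

We use dyadic cubes $Q$ on $E$ as in \cite[Section 3.1]{FLM}, so that
$E\cap B(x_Q,a_0\ell(Q))\subset Q\subset B(x_Q,\ell(Q))$. A family of cubes
\emph{packs} if, for each $Q_0$, the measures of its members contained in $Q_0$
add up to at most $C\sigma(Q_0)$. By the bilateral weak geometric lemma
\cite[Theorem I.2.4]{DS}, $E$ is uniformly rectifiable if, for each $\eps>0$,
the cubes $Q$ such that $E$ is not bilaterally $\eps\ell(Q)$-close to a
$d$-plane in $B(x_Q,3\ell(Q))$ pack.

\subsection{A weak distance to flat measures}
For a distribution $\tau$, define the rescaling
$\tau_{x,r}(\phi)=r^{-d}\tau(\phi((\cdot-x)/r))$. Replacing $\sigma$ by
$\sigma_{x,r}$ replaces $D$ by $D(x+r\,\cdot)/r$. Fix $J=n+2$, $N=J+n$ and
$\alpha=\min(1,\beta)/4$. For $x\in\R^n$ and $r>0$, put
\begin{gather*}
[\tau](x,r)=\sup\{|\tau_{x,r}(\phi)|:\ \phi\in C_c^\infty(B_1),\
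\|\phi\|_{C^N}\le1\},\\
\Phi(x,r)=r^{-J}(1+|x|+r)^{J+\alpha},\qquad
\|\tau\|=\sup_{x,r}\frac{[\tau](x,r)}{\Phi(x,r)}.
\end{gather*}
The \emph{excess} of $\sigma$ at $x\in E$ is
$\E(x,r)=\inf\{\|\sigma_{x,r}-\nu\|:\nu\text{ flat}\}$. When it is small, a
nearly optimal $\nu$ has density $\approx1$ and its plane passes near $0$.

\begin{lemma}\label{Lnorm}
\begin{enumerate}
\item[(a)] $\|\tau_{x,r}\|\le\Phi(x,r)\|\tau\|$.
\item[(b)] If $\|\tau_j\|\le C$ and $\tau_j\to0$ as distributions, then
$[\tau_j]\to0$ locally uniformly in $\R^n\times(0,\infty)$.
\item[(c)] $\E$ is continuous in $(\sigma,x,r)$, for weak convergence of
measures with the same constant $C_0$.
\item[(d)] Let $\nu$ be flat, with plane $\Pi$ and density $\approx1$, and let
$\|\sigma-\nu\|\le\eps$. Given $\rho>1$, if $\eps$ is small enough, then $E$ and
$\Pi$ are bilaterally $C_\rho\eps^{1/J}$-close in $B_\rho$. Moreover
$|\psi*(\sigma-\nu)|\le C_{\rho,\psi}\,\eps$ on
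$B_\rho\cap\{\dist(\cdot,\Pi)\ge1/\rho\}$ for every kernel $\psi$ that is smooth
off $0$ and homogeneous of degree at most $-s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $\Phi(x+rx',rr')\le\Phi(x,r)\Phi(x',r')$.

For (b), mollify a test function $\phi$ at scale $\rho$, with a kernel whose
moments of orders $1$ to $N$ vanish. Then
$|\nabla^i(\phi-\phi_\rho)|\lesssim\rho^{N-i}$ for $i\le N$. A partition of
unity at scale $\rho$ gives
$|(\tau_j)_{x,r}(\phi-\phi_\rho)|\lesssim\rho^{N+d-J-n}=\rho^d$. For fixed
$\rho$, the functions $\phi_\rho$ form a precompact set of test functions.

For (c), let $\sigma_j\rightharpoonup\sigma$. The functions $[\sigma_j-\sigma]$
are uniformly bounded and $\Phi$ is proper, so (b) gives
$\|\sigma_j-\sigma\|\to0$.

For (d), if $y\in B_\rho$ lies in one support and $B(y,r)$, $r\le1$, misses the
other, then $1\lesssim[\sigma-\nu](y,r)\le C_\rho\eps r^{-J}$. We may therefore
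cut off the singularity of $\psi$. The part of $\psi$ at scale $2^i$ contributes
at most $C\eps2^{i(\alpha-\beta)}$.
\end{proof}

\section{The direct implications}\label{Sdirect}

\subsection{Reductions}
The implications (iv)$\Rightarrow$(v) and (ii)$\Rightarrow$(iii) are immediate.
The weak DKP condition and the Poincar\'e inequality give $\osc A\in CM$, so
(iii)$\Rightarrow$(i) follows from Theorem \ref{Main2}. The implication
(i)$\Rightarrow$(iv) is \cite[Theorem 1.12]{FLM} when $d=n-1$ and $\Omega$ has
Harnack chains. When $d<n-1$ it is \cite[Theorem 2.21]{DFM}, as restated in
\cite[Section 1.3]{FL}.

Let us check (v)$\Rightarrow$(ii). The set $Z=\{X:|X-Y|\le100\delta(X)\}$ is
Carleson, since $\delta^{d-n}\lesssim|X-Y|^{d-n}$ on it. As $\gamma_G$ is
bounded, it is enough to integrate over $B(x,r)\setminus Z$ with
$r<\diam E/10$. Put $\rho(y)=\min(r,|y-Y|/50)$. Choose disjoint balls
$B(y_i,\rho(y_i))$ centered in $E\cap B(x,2r)$ whose $5$-fold dilates cover that
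set. If $X\in\Omega\cap B(x,r)\setminus Z$, then $B_X$ lies in one of the balls
$B(y_i,7\rho(y_i))$, and (v) applies to these. Since
$\sum\rho(y_i)^d\lesssim r^d$, Fubini's theorem gives (ii).

It remains to prove (i)$\Rightarrow$(ii) for $d=n-1$. By
\cite[Lemma 2.1]{FLM}, we may assume that $\mathcal B$ is bounded and elliptic
and that $\delta|\nabla\mathcal B|\le C$. We have
\begin{equation}\label{aCM}
\mathfrak a:=D|\nabla^2D|+D|\nabla\mathcal B|+|\mathcal C|\in CM.
\end{equation}
Indeed, it is shown in \cite[Section 2]{DEM} that for each $X$ there is a flat
$\nu$ such that $\delta^{\beta+i}|\nabla^iK_0*(\sigma-\nu)(X)|$, $i\le2$, is
bounded by a sum of Tolsa's $\alpha$-numbers \cite{T} that belongs to $CM$. The
regularized distance of $\nu$ has zero Hessian in codimension one. (If $E$ is
bounded, add to it a hyperplane at distance $10\diam E$. This changes the
quantities above by $O((\delta/\diam E)^\beta)$.)

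\subsection{An integration by parts}
The next lemma is a variant of the computation in \cite[Section 7]{FLM}. We keep
the sign of the last term, which will spare us the $A_\infty$ property and the
comparison principle.

\begin{lemma}\label{Libp}
Let $0\le\phi\le1$ be Lipschitz and compactly supported in $\Omega$, with
$\partial_nD\gtrsim1$ on $\supp\phi$. Let $u$ be a positive solution near
$\supp\phi$, and $w=\ln(u/D)$. Then
\[
c\int\phi^2D|\nabla w|^2\le
C\int\Big(|\nabla\phi|+D|\nabla\phi|^2+\phi^2\frac{\mathfrak a^2}{D}\Big)
+\int w\,\partial_n(\phi^2).
\]
\end{lemma}

\begin{proof}
Put $\lambda=\partial_nD/(\mathcal B\nabla D\cdot\nabla D)\approx1$. The vector
$\xi=\lambda\mathcal B\nabla D-e_n$ is orthogonal to $\nabla D$. Hence
$\xi=M\nabla D$ for the antisymmetric matrix
$M=(\xi\otimes\nabla D-\nabla D\otimes\xi)/P$, and
$D|\nabla\lambda|+D|\nabla M|\lesssim\mathfrak a$. Let $\tilde w=w-\ln\lambda$.
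Testing the equation with $\phi^2\lambda D/u$ gives
\begin{multline*}
\int\phi^2\lambda D\,A\nabla w\cdot\nabla\tilde w
=\int\lambda A(\nabla D+D\nabla w)\cdot\nabla(\phi^2)\\
-\int\phi^2(e_n+M\nabla D+\lambda\mathcal C\nabla D)\cdot\nabla\tilde w.
\end{multline*}
The term with $e_n$ equals $\int\tilde w\,\partial_n(\phi^2)$. By antisymmetry,
the term with $M$ equals
$\sum_{i,l}\int D\,\partial_l(\phi^2M_{il})\,\partial_i\tilde w$. Ellipticity
and Young's inequality finish the proof.
\end{proof}

\subsection{Proof of (i)$\Rightarrow$(ii) when $d=n-1$}
Let $\omega_*$ be the elliptic measure of the adjoint of $L$. We use the maximum
principle and two standard facts that require no connectivity (see
\cite[Section 2]{CHM} and \cite[Chapter 6]{HKM}). First,
$G(X,Y)\approx\delta(Y)^{2-n}$ when $|X-Y|=\delta(Y)/2$, and likewise for the
adjoint. Second, Bourgain's estimate $\omega_*^Z(B(y,r))\gtrsim1$ holds for
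$y\in E$ and $Z\in\Omega\cap B(y,c_1r)$.

We also use the corona decomposition in \cite[Section 2]{HMM}. Given
$\eta\ll1\ll K$, the cubes split into bad cubes and coherent regimes $S$. The
bad cubes and the top cubes $Q(S)$ pack. For each $S$ there is an
$\eta$-Lipschitz graph $\Gamma$ that is bilaterally $\eta\ell(Q)$-close to $E$
in $B(x_Q,K\ell(Q))$ for all $Q\in S$.

Let $W_Q$ be the set of $X\in\Omega$ with $\ell(Q)/2<\delta(X)\le\ell(Q)$ that
have a nearest boundary point in $Q$. A bad cube contributes at most
$C\sigma(Q)$. So it is enough to prove that
\begin{equation}\label{regime}
\int_{\bigcup_{Q\in S}W_Q}\gamma_G^2\,\delta^{-1}dX\lesssim\ell^{n-1},
\qquad\ell=\ell(Q(S)),
\end{equation}
when $S$ is a regime, or the part of a regime below one of its cubes.

Write $\Gamma=\{x_n=g(x)\}$ and, in this proof only, $t=x_n-g(x)$. Let
$h_0(x)=\inf_{Q\in S}(|x-x_Q'|+\ell(Q))$, where $x_Q'$ is the projection of
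$x_Q$. With $\Lambda=100/c_1$, consider the connected set
\[
\mathcal R=\{0<t\le100\ell,\ h_0\le\Lambda t\}.
\]
For $Z\in\mathcal R$, coherence gives $Q\in S$ with
$t/100\le\ell(Q)\le2\Lambda t$ and $|Z-x_Q|\lesssim\Lambda t$. For $K$ large,
$E$ and $\Gamma$ are therefore $2\Lambda\eta t$-close in $B(Z,Kt/200)$. If
$\eta$ is small, it follows that $\delta\approx t$ on $\mathcal R$ and
\[
\partial_nD(Z)=\frac s\beta D^{\beta+1}\int(Z-y)_nK_2(Z-y)\,d\sigma(y)
\ge c-C\Lambda\eta-CK^{-\beta-1}\gtrsim1.
\]
So $\mathcal R$ is either disjoint from $\Omega$, in which case we ignore it, or
contained in $\Omega$. In the latter case let $Y$ be the point above
$x'_{Q(S)}$ with $t=50\ell$, and put $u=\ell^{n-1}G^Y$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1/20]$ and to
$1$ on $[1/10,\infty)$. With $h=h_0+\eps$, apply Lemma \ref{Libp} to
\[
\phi=\chi(t/h)\,\big(1-\chi(t/(40\ell))\big).
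\]
We have $|\nabla\phi|\lesssim1/t$, and $\nabla\phi$ is supported in
$\{h/20\le t\le h/10\}\cup\{2\ell\le t\le4\ell\}$. With \eqref{aCM}, the first
integral on the right is $O(\ell^{n-1})$. On $\supp\phi\cap\{t\ge2\ell\}$, the
Harnack inequality gives $|w|\le C$. Where $t<2\ell$, we have
$\partial_n\phi\ge0$ and $w\le u/D$. Therefore
\[
\int w\,\partial_n(\phi^2)\le C\ell^{n-1}+C\int_\Sigma u\,t^{-2},
\qquad\Sigma=\{h/20\le t\le h/10,\ t<2\ell\}.
\]
For $Z\in\Sigma$, the vertical segment from $Z$ down to height $c_1t/2$ stays in
$\mathcal R$. Bourgain's estimate and the Harnack inequality show that
$\omega_*(B(Z,3t))\gtrsim1$ for poles in $B(Z,\delta(Z)/2)$. By the maximum
principle, $G^Y(Z)\lesssim t^{2-n}\omega_*^Y(B(Z,3t))$. If $y\in B(Z,3t)$, then
$t\approx h(y')$ because $h$ is $1$-Lipschitz. Hence
\[
\int_\Sigma u\,t^{-2}\lesssim\ell^{n-1}\int_E\int_{\{Z\in\Sigma:\,|Z-y|<3t\}}
t^{-n}\,dZ\,d\omega_*^Y(y)\lesssim\ell^{n-1}.
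\]
Letting $\eps\to0$, we get $\int D|\nabla w|^2\lesssim\ell^{n-1}$ over
$\{h_0/10<t\le2\ell\}$. The same argument applies below $\Gamma$. For $Q\in S$
and $X\in W_Q$, the ball $B_X$ lies in one of these two regions. So
\eqref{regime} follows from Fubini's theorem.\qed

\section{The limiting equation}\label{Smodel}

\begin{definition}
A \emph{model} is a pair $(\sigma,U)$ with the following properties. The measure
$\sigma$ satisfies \eqref{AR} and has unbounded support $E$. The set $U$ is a
union of components of $\R^n\setminus E$ and satisfies the corkscrew condition
at all points of $E$. On each component of $U$ we have
$\diver(D^{-k}A\nabla D)=0$, for a constant symmetric matrix
$C_0^{-1}\le A\le C_0$ that may depend on the component and equals $I$ if
$k\ne0$.
\end{definition}

Rescalings of models are models. A sequence of models with the same $C_0$, and
with $\dist(0,E_j)$ bounded, has a subsequence that converges to a model. Indeed,
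we may assume that $\sigma_j\rightharpoonup\sigma$. Then $E_j\to E$ locally in
the Hausdorff distance, and $D_j\to D$ smoothly off $E$. After a diagonal
extraction, we let $U$ be the union of the components whose compact subsets
eventually lie in $U_j$.

Let $\ell_X(y)=D(X)+\nabla D(X)\cdot(y-X)$, and define
\begin{gather*}
W(X)=\frac{s(s+2)}{\beta}D^q\int\ell_X(y)^2K_4(X-y)\,d\sigma(y),\\
\bar y(X)=\frac1{R_2}\int y\,K_2(X-y)\,d\sigma(y).
\end{gather*}
Thus $W\ge0$, and $W=0$ when $\sigma$ is flat. For $A=I$ the equation reads
$D\Delta D=kP$.

\begin{lemma}\label{Lid}
In an open set where $D\Delta D=kP$, we have $P\approx1$ and
\begin{gather}
sR_2=\beta D^{-q}P,\qquad D\nabla D=P\,(X-\bar y),\label{bary}\\
D^2\Delta P-(a+k-1)D\nabla D\cdot\nabla P=\kappa W.\label{key}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{K},
\[
smR_2=\Delta(D^{-\beta})=\beta D^{-q}\big((\beta+1)P-D\Delta D\big)
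=\beta mD^{-q}P.
\]
Since $m\ne0$, we get the first identity, and $P\approx1$ because
$R_2\approx\delta^{-q}$. The second follows from $\nabla R_0=-sR_2(X-\bar y)$.

Put $T=D\nabla D\cdot\nabla$ and, for $i=0,1,2$,
\[
M_i=\frac{s(s+2)}\beta D^{q+2-i}\int\big(\nabla D\cdot(X-y)\big)^iK_4(X-y)
\,d\sigma(y),
\]
so that $W=M_0-2M_1+M_2$. We use $\nabla^2K_0=-sK_2I+s(s+2)K_4\,X\otimes X$ for
$M_2$, and \eqref{K} for the other two:
\begin{align*}
M_2&=\beta^{-1}D^q\,\nabla^2(D^{-\beta})(\nabla D,\nabla D)+P^2
=qP^2-\tfrac12TP,\\
M_1&=-D^q\,T(D^{-q}P)=qP^2-TP,\\
\kappa M_0&=D^{q+2}\Delta(D^{-q}P)=\kappa qP^2-2q\,TP+D^2\Delta P.
\end{align*}
Hence $\kappa W=D^2\Delta P-(2q-\frac32\kappa)TP$, and
$2q-\frac32\kappa=a+k-1$.
\end{proof}

\begin{lemma}\label{Lplane}
Let $d$ be an integer, and let $\sigma$ be Ahlfors regular with unbounded
support $E\subset\R^d$. If $D\Delta D=kP$ in a component of
$\R^n\setminus\R^d$, then $\sigma$ is flat.
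\end{lemma}

\begin{proof}
Here $D$ depends only on $(x,t)$, so the equation holds everywhere off $E$. By
\eqref{bary}, $DD_t=tP\ge tD_t^2$, whence $0<D_t\le D/t$. Write $\sigma=f\,dx$.
Then $(t/D)^\beta=c\,\varphi_t*f$ for a positive approximate identity
$\varphi_t$, and this is nondecreasing in $t$. Its gradient is $O(1/t)$, so
$\varphi_t*f$ increases to a constant $f_\infty>0$. Thus $f\le f_\infty$ and
$\varphi_t*(f_\infty-f)(0)\to0$, which forces $\delta(x,0)=o(|x|)$ at infinity.

An integral curve of $\nabla D$ starting in $\R^d\setminus E$ would stay in
$\R^d$, and $D$ would grow linearly along it since $P\approx1$. So $E=\R^d$ and
$D\approx t$.

Let $F=\ln(D^2/t)=\ln t+O(1)$. The identity $DD_t=tP$ says that
$t^2|\nabla F|^2=1$. In the hyperbolic half-space $\{(x,t):t>0\}$, the gradient
lines of $F$ are therefore complete geodesics along which $F\to\infty$. They
must be vertical. So $\nabla_xD=0$, and $f$ is constant.
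\end{proof}

\begin{lemma}\label{Ltangent}
Let $(\sigma,U)$ be a model. Let $X_j\in U$ be such that $P(X_j)$ tends to
$\sup_UP$ if $\kappa\ge0$, and to $\inf_UP$ if $\kappa<0$. Then $d$ is an
integer, and every weak limit of $\sigma_{X_j,\delta(X_j)}$ is flat.
\end{lemma}

\begin{proof}
In the limiting model, $P$ attains its extremum at $0$. Let $U_0$ be the
component of $0$.

If $k=0$, then $\kappa>0$ and
$\diver(A\nabla P)=2\sum_iA\nabla\partial_iD\cdot\nabla\partial_iD$. By the
strong maximum principle, $D$ is affine in $U_0$, which is then a half-space.
Lemma \ref{Lid} applies and gives $W=0$, so $E\subset\partial U_0$. Lemma
\ref{Lplane} concludes.

If $k\ne0$, then $P$ is constant in $U_0$ by \eqref{key} and the strong maximum
principle. If $k<0$, we have $\kappa>0$, so $W=0$ and $E$ lies in a hyperplane.
This is impossible as $d>n-1$. If $k>0$, then $U_0=\R^n\setminus E$, and we use
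the following result of \cite[Section 3]{DEM}: if $|\nabla D|$ is constant on
$\R^n\setminus E$, then $d$ is an integer and $\sigma$ is flat.
\end{proof}

\section{Linearization at a flat measure}\label{Slin}

Let $d$ be an integer. A \emph{flat variation} of a flat measure $\nu$ is the
derivative at $\nu$ of a smooth curve of flat measures. If $\nu$ is carried by
$\R^d$, these are the distributions
$f\otimes\delta_0+\sum f_i\otimes\partial_i\delta_0$ with $f$ constant and $f_i$
affine. Here $\delta_0$ is the Dirac mass in the variable $z$.

\begin{proposition}\label{Plin}
Let $(\sigma_j,U_j)$ be models with the same $C_0$, and let $\nu_j$ be flat
measures that converge to a flat measure $\nu$. If
$\|\sigma_j-\nu_j\|\le C\eps_j$ and $\eps_j\to0$, then a subsequence of
$\tau_j=(\sigma_j-\nu_j)/\eps_j$ converges to a flat variation of $\nu$.
\end{proposition}

\begin{proof}
{\bf Step 1: The linearized equation.}
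After rigid motions and multiplication by constants, we may assume that
$\nu_j=\nu$ is carried by $\R^d$ and has regularized distance $t$. Extract a
limit $\tau$. It is supported in $\R^d$, and $\|\tau\|<\infty$. Let $H$ be
$\R^n\setminus\R^d$ if $k\ge1$. If $k=0$, the corkscrew condition provides a
side $H=\{z>0\}$ of $\R^d$ whose compact subsets eventually lie in one component
of $U_j$. Let $A_j\to A$ be the matrices on these components, and put
$L_j=\diver A_j\nabla$ and $L_A=\diver A\nabla$.

Let $F=K_0*\tau$. By Lemma \ref{Lnorm}(d), $v_j=(D_j-t)/\eps_j$ converges
smoothly in $H$ to $v=-\beta^{-1}t^{\beta+1}F$. The equation says that
$D_j^{1-k}$ (or $\ln D_j$ if $k=1$) is annihilated by $L_j$, and the same is
true with $t$ in place of $D_j$. So $L_A(t^{-k}v)=0$, that is,
\begin{equation}\label{lin}
L_A(t^mF)=0\quad\text{in }H.
\end{equation}
Since $\|\tau_{0,\rho}\|\lesssim\rho^\alpha$ for $\rho\ge1$, we also have
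\begin{equation}\label{growth}
|\nabla^iv|\lesssim t^{1+\alpha-i}
\quad\text{in each cone }\{t\ge c(1+|x|)\}.
\end{equation}

\smallskip\noindent{\bf Step 2: $\tau$ has transversal order one.}
The measures $|y''|^2\tau_j=|y''|^2\sigma_j/\eps_j$ are positive and locally
bounded, and their supports tend to $\R^d$. So $\tau$ is annihilated by the
cubic monomials in $y''$, and
\[
\tau=f\otimes\delta_0+\sum f_i\otimes\partial_i\delta_0
+\sum f_{il}\otimes\partial_i\partial_l\delta_0,
\]
where $(f_{il})$ is a positive semidefinite matrix of measures. As $r\to0$,
\begin{equation}\label{approxid}
r^\beta K_0(x,rz)\to c\,|z|^{-\beta}\times(\text{Dirac mass at }x=0),
\end{equation}
together with its $z$-derivatives. Hence $r^{q}F(x,rz)$ tends to
$c\sum f_{il}(x)\partial_i\partial_l|z|^{-\beta}$ as a distribution, and
\eqref{lin} gives $\Delta_z(t^m\sum f_{il}\partial_i\partial_lt^{-\beta})=0$.
Take the mean over the direction $e$ of $z$ (there is no need to if $k=0$).
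Since
\[
\Delta_z(t^m\Delta_zt^{-\beta})=2(k+1)\beta m\,t^{-k-3}\ne0,
\]
the trace of $(f_{il})$ vanishes. So $f_{il}=0$.

\smallskip\noindent{\bf Step 3: The case $k\ge1$.}
The even and odd parts of $F$ in $z$ are $F_0=K_0*(f\otimes\delta_0)$ and
$-s\sum z_iF_i$, where $F_i=K_2*(f_i\otimes\delta_0)$. Both satisfy \eqref{lin}.
The functions $F_0$ and $F_i$ depend only on $(x,t)$. By \eqref{K},
$t\Delta F_0=-m\partial_tF_0$ and $t\Delta F_i=-(m+2)\partial_tF_i$. Therefore
\[
\Delta(t^mF_0)=mt^{m-2}(t\partial_t+\beta)F_0,\qquad
\Delta(t^mz_iF_i)=mt^{m-2}z_i(t\partial_t+q)F_i.
\]
So $t^\beta F_0$ and $t^qF_i$ do not depend on $t$. Letting $t\to0$, we see that
they are constant multiples of $f$ and $f_i$. Letting $t\to\infty$ in
\eqref{growth}, we get $\nabla f=0$ and $\nabla^2f_i=0$.

\smallskip\noindent{\bf Step 4: The case $k=0$, $\beta\ne1$.}
When $k=0$, it suffices to show that $v$ is affine. Indeed, flat variations
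produce all affine functions $v$, and $F|_H$ determines $f_1$ and then $f$ by
\eqref{approxid}.

By \eqref{K}, the operator $t\Delta+(m+i)\partial_t$ maps $K_i(X-y)$ to a
constant multiple of $y_nK_{i+2}(X-y)$. Since $y_n^2\tau=0$, we obtain
\[
\big(t\Delta+(m+2)\partial_t\big)\big(t\Delta+m\partial_t\big)(t^{-m}v)=0.
\]
With $m=\beta+1$, this expands to $t^2h_2+th_1+h_0=0$, where
\[
h_2=\Delta^2v,\qquad h_1=2(1-\beta)\Delta v_t,\qquad
h_0=(1-\beta)\big(\Delta v-(\beta+1)v_{tt}\big).
\]
Each $h_i$ is annihilated by $L_A$, and tends to $0$ along rays of direction
$Ae_n$ by \eqref{growth}. Applying $L_A^2$ gives $(Ae_n\cdot\nabla)^2h_2=0$, so
$h_2=0$. Applying $L_A$ then gives $h_1=0$, and so $h_0=0$. As $\beta\ne1$, it
follows that $v_{ttt}=0$. Thus $\nabla^2v$ is a polynomial in $t$ that tends to
$0$ at infinity, and $v$ is affine.

\smallskip\noindent{\bf Step 5: The case $k=0$, $\beta=1$.}
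Now $K_0=|X|^{-n}$, and $X_nK_0$ is harmonic. So $\Delta^l(X_n^iK_0)=0$ for
$1\le i\le l$. Expanding $t^l=((t-y_n)+y_n)^l$, we find
\begin{equation}\label{poly}
\Delta^l(t^l/D_j)=c_l\int y_n^lK_{2l}(X-y)\,d\sigma_j(y),\qquad c_l>0.
\end{equation}

We first bound the height. Let
$\mathcal H(\rho)=\rho^{-d-2}\int_{B_\rho}y_n^2\,d\sigma_j\le C$. We claim that,
for $\rho\ge1$ and small $\lambda>0$,
\begin{equation}\label{height}
\mathcal H(\rho)\le C\lambda\sum_{i\ge0}2^{-5i}\mathcal H(2^i\rho)
+C_\lambda\eps_j^2\rho^{2\alpha}.
\end{equation}
This is trivial unless $\eps_j\rho^\alpha$ is small in terms of $\lambda$, and
then scaling reduces it to $\rho=1$. Since
$t^2/D_j=t-\eps_jv_j+O(\eps_j^2)$ and $L_jv_j=0$, we have
$L_j\Delta^2(t^2/D_j)=O(\eps_j^2)$ locally in $H$. Take a smooth $\zeta\ge0$ on
$\R^d$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. By \eqref{poly},
\[
\int y_n^2\,\Theta\,d\sigma_j=O_\lambda(\eps_j^2),\qquad
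\Theta(y)=\int\zeta(x)(L_jK_4)(x-y',\lambda-y_n)\,dx.
\]
On $E_j\cap B_3$ we have $|y_n|\le\lambda/2$. Since $\int K_4(x,t)dx=ct^{-5}$,
we get $\Theta(y)\ge c\lambda^{-7}\zeta(y')-C\lambda^{-6}$ there. Outside $B_3$,
$|\Theta(y)|\lesssim|y|^{-n-6}$. This proves \eqref{height}. Dividing by
$\rho^{2\alpha}$, taking the supremum and fixing $\lambda$ small, we get
$\mathcal H(\rho)\lesssim\eps_j^2\rho^{2\alpha}$ for $\rho\ge1$.

Since $y_n\to0$ locally uniformly on $E_j$, the right-hand side of \eqref{poly}
for $l=3$ is now $o(\eps_j^2)$, with its derivatives. Also
\[
t^3/D_j=t^2-\eps_jtv_j+\eps_j^2v_j^2+O(\eps_j^3),\qquad L_j^2(tv_j)=0.
\]
Hence $L_A^2\Delta^3(v^2)=0$. So for each $l\ge2$, the function
$S_l=L_A^l(v^2)\approx_l|\nabla^lv|^2$ is nonnegative and satisfies
$\Delta^3S_l=0$. Its spherical means are polynomials of degree at most $4$ in
the radius. Thus $\int_{2B}S_l\le C_n\int_BS_l$ whenever $2B\subset H$.

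Unless $S_l\equiv0$, a chain of balls shows that the integral of $S_l$ over
$B(\rho e_n,\rho/4)$ decays no faster than a power of $\rho$ that depends only
on $n$. For $l$ large this contradicts \eqref{growth}. So $v$ is a polynomial,
and it is affine by \eqref{growth}.
\end{proof}

\section{Improvement of flatness}\label{Sreg}

\begin{lemma}\label{Ldecay}
If $(\sigma,U)$ is a model, $\nu$ is flat, and $[\sigma-\nu](x,r)\le Cr^{-J}$
for all $x$ and $r$, then $\sigma=\nu$.
\end{lemma}

\begin{proof}
Normalize so that $\nu$ is carried by $\R^d$ and has regularized distance $t$.
Testing with $|y''|^2$ times a cut-off gives
$\int_{B_r}|y''|^2d\sigma\lesssim r^{d+2-J}\to0$. So $E\subset\R^d$. If
$k\ge1$, then $\sigma$ is flat by Lemma \ref{Lplane}, and the decay forces
$\sigma=\nu$.

If $k=0$, then $U$ contains a side of $\R^d$. There, $D-t$ is a bounded solution
of a constant coefficient equation. It is nonnegative on $\R^d$, hence
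everywhere, and it is $O(t^{1-J})$ by a rescaling of Lemma \ref{Lnorm}(d). A
positive solution in a half-space cannot decay faster than $t^{-d}$. So $D=t$,
and $\sigma=\nu$ by \eqref{approxid}.
\end{proof}

\begin{proposition}\label{Preg}
There are $\eps_0>0$ and $\theta\in\{2^{-l}:l\ge2\}$, depending only on $n$,
$d$, $\beta$ and $C_0$, such that in every model
\[
\E(x,r)\le\eps_0\quad\Longrightarrow\quad
\E(y,\theta r)\le\tfrac12\E(x,r)\ \text{ for }y\in E\cap\overline B(x,r).
\]
\end{proposition}

\begin{proof}
Take models with $0\in E_j$ and $0<\eps_j=\E_j(0,1)\to0$, and points
$y_j\in E_j\cap\overline{B_1}$. It suffices to show that
$\liminf\E_j(y_j,\theta)/\eps_j\le C\theta^\alpha$, with $C$ independent of
$\theta$ and of the sequence.

Apply Proposition \ref{Plin} to nearly optimal flat measures, and then move
these by $\eps_j$ times the limiting flat variation. The move costs
$O(\eps_j)$ in norm. Along a subsequence, we obtain flat measures $\nu_j$ such
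that $\tau_j=(\sigma_j-\nu_j)/\eps_j$ satisfies $\|\tau_j\|\le C$ and
$\tau_j\to0$. We claim that
\begin{equation}\label{small}
\sup\{r^J[\tau_j](x,r):|x|\le2,\ r\le1\}\to0.
\end{equation}

Otherwise, along a subsequence, $[\tau_j](x_j,r_j)\ge\eta r_j^{-J}$ for some
$\eta>0$, and $r_j\to0$ by Lemma \ref{Lnorm}(b). Let $\sigma_j'$ and $\nu_j'$ be
the rescalings at $(x_j,r_j)$, and let $\eps_j'=\eps_jr_j^{-J}$. Then
\begin{gather*}
[\sigma_j'-\nu_j'](0,1)\ge\eta\eps_j',\\
[\sigma_j'-\nu_j'](x,r)\le C\eps_j'r^{-J}\big(3+r_j(|x|+r)\big)^{J+\alpha}.
\end{gather*}
The first inequality shows that $\eps_j'$ is bounded and that one of the two
supports meets $B_1$. The second, with $r$ large and fixed, shows that both
supports meet a fixed ball. So we may pass to limits. If $\eps_j'$ stays away
from $0$, the limit contradicts Lemma \ref{Ldecay}. If $\eps_j'\to0$, then
Proposition \ref{Plin} and Lemma \ref{Lnorm}(b) give a nonzero flat variation
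$\tau$ with $[\tau](0,r)\lesssim r^{-J}$. But a nonzero flat variation satisfies
$[\tau](0,r)\gtrsim1/r$ for large $r$. This proves \eqref{small}.

Now
\[
\frac{\E_j(y_j,\theta)}{\eps_j}\le
\sup_{x,r}\frac{[\tau_j](y_j+\theta x,\theta r)}{\Phi(x,r)}.
\]
Where $\theta(|x|+r)\le1$, the quotient tends to $0$ uniformly by \eqref{small}.
Elsewhere, $\Phi(y_j+\theta x,\theta r)\le3^{J+\alpha}\theta^\alpha\Phi(x,r)$,
so the quotient is at most $C\theta^\alpha$.
\end{proof}

Define $\mu\in(0,1/2]$ by $\theta^\mu=1/2$. By iteration and Lemma
\ref{Lnorm}(a), $\E(x,r)\le\eps_0$ implies
\begin{equation}\label{decay}
\E(y,\rho)\le C(\rho/r)^\mu\E(x,r)\qquad
\text{for }y\in E\cap\overline B(x,r),\ \rho\le r.
\end{equation}

\section{The converse}\label{Sconv}

We prove Theorem \ref{Main2}. Call a cube $Q$ \emph{$\eta$-good} if
$\ell(Q)\le\eta^2\diam E$ and the set
\[
\{X\in\Omega\cap B(x_Q,\ell(Q)/\eta):\ \delta(X)\ge\eta\ell(Q),\
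\gamma_L(X)+\osc A(X)>\eta\}
\]
has Lebesgue measure at most $\eta\ell(Q)^n$. For fixed $\eta$ these sets have
bounded overlap. So, by assumption, the cubes that are not $\eta$-good pack.

\begin{lemma}\label{Llimit}
If $Q_j$ is $\eta_j$-good and $\eta_j\to0$, then a subsequence of the rescalings
of $(\sigma,\Omega)$ at $(x_{Q_j},\ell(Q_j))$ converges to a model.
\end{lemma}

\begin{proof}
Extract a limit $(\sigma_\infty,U)$ as in Section \ref{Smodel}. Only the
equation needs checking. Let $X\in U$. There are points $X_j\to X$ at which the
rescaled $\gamma_L+\osc A$ tends to $0$. So on $B=B(X,\delta_\infty(X)/5)$ there
are positive solutions $u_j$ such that $w_j=\ln(u_j/D_j)$ satisfies
$\nabla w_j\to0$ in $L^2(B)$. Along a subsequence, $A_j$ tends in $L^1(B)$ to a
constant elliptic matrix $A_0$, which is $I$ if $k\ne0$. For
$\phi\in C_c^\infty(B)$, test the equation of $u_j$ with $\phi D_j/u_j$:
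\[
\int D_j^{-k}A_j(\nabla D_j+D_j\nabla w_j)\cdot(\nabla\phi-\phi\nabla w_j)=0.
\]
In the limit, $\diver(D_\infty^{-k}A_0\nabla D_\infty)=0$ in $B$, and we may
replace $A_0$ by its symmetric part. After a diagonal extraction, the matrices
agree on overlapping balls, hence on each component of $U$.
\end{proof}

Good cubes exist for every $\eta$, since the family of all cubes does not pack.
So $d$ is an integer by Lemma \ref{Ltangent}.

From now on we keep only the generations of cubes for which $\ell(Q)$ is a power
of $\theta$. Fix $\eps\le\eps_0$, and call $Q$ \emph{flat} if
$\E(x_Q,\ell(Q))\le\eps$. We claim that there are $\eta$ and $N_0$ such that:
\begin{enumerate}
\item[(a)] every child of a flat $\eta$-good cube is flat;
\item[(b)] every $\eta$-good cube has a flat descendant within $N_0$
generations.
\end{enumerate}
If (a) failed for a sequence $\eta_j\to0$, Lemmas \ref{Llimit} and
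\ref{Lnorm}(c) would give a model with $\E(0,1)\le\eps\le\E(y,\theta)$ and
$|y|\le1$. This contradicts Proposition \ref{Preg}.

If (b) failed for cubes $Q_j$, with $\eta=1/j$ and $N_0=j$, pass again to a
limiting model. Apply Lemma \ref{Ltangent} to a blow-up of this model at $0$. By
continuity of $\E$, the model itself contains a pair $(y,r)$ with $|y|<a_0/2$
and $\E(y,r)\le\eps_0$. By \eqref{decay}, there is $i$ with $\theta^i<r$ such
that $\E(\cdot,\theta^i)<\eps$ on the support in $\overline B(y,r)$. Take points
of the rescaled cubes $Q_j$ that tend to $y$. For large $j$, the descendants of
generation $i$ that contain these points are flat, a contradiction.

Let $\mathcal F$ be the family of flat cubes whose parent is not flat. Between
two nested members of $\mathcal F$ there is a flat cube with a non-flat child,
and by (a) that cube is not $\eta$-good. Hence, for each $Q_0$,
\[
\sum_{Q\in\mathcal F,\ Q\subset Q_0}\mathbf 1_Q\le\mathbf 1_{Q_0}
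+\sum_{Q\subset Q_0,\ Q\text{ not $\eta$-good}}\mathbf 1_Q,
\]
and $\mathcal F$ packs. By (b), each non-flat $\eta$-good cube contains a member
of $\mathcal F$ at most $N_0$ generations below it. So the non-flat cubes pack.
As $\eps$ is arbitrary and $\theta$ is fixed, Lemma \ref{Lnorm}(d) and the
bilateral weak geometric lemma show that $E$ is uniformly rectifiable.\qed

\section{Proof of Theorem \ref{Main3}}\label{Srigid}

In this section all models have $U=\R^n\setminus E$ and $A=I$. By Lemma
\ref{Ltangent}, $d$ is an integer. A bar over a function of $(x,te)$ denotes its
mean over $e\in\mathbb S^k$. We write
\[
\mathcal L=t^2\Delta-(a+k-1)t\partial_t.
\]
On functions of $(x,t)$, this operator equals
$t^2\Delta_x+t\partial_t(t\partial_t-a)$.

\subsection{A second order expansion}

\begin{lemma}\label{Lsecond}
Let the models $\sigma_j$ converge to the flat measure $\nu$ on $\R^d$ whose
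regularized distance is $t$. Suppose that $\eps_j\to0$ and that
$\eps_j^{-2}(|P_j-1|+|\nabla P_j|+W_j)$ is locally bounded in $\{t>0\}$. Then,
along a subsequence and locally in $\{t>0\}$, we have
$(P_j-1)/\eps_j^2\to p$ in $C^1$ and $W_j/\eps_j^2\to V$ uniformly, and
$\mathcal Lp=\kappa V$.

Suppose in addition that $p$ extends continuously to $\R^n$, with trace $p_0$ on
$\R^d$, and that $V\lesssim t^\mu$ on bounded sets. Then there are
$\lambda\ge0$ and a harmonic polynomial $b:\R^d\to\R^{k+1}$ such that
\begin{gather}
\bar V(x,t)=c\,t^q\int_{\R^d}
\frac{|b(y)-b_x(y)|^2}{(t^2+|x-y|^2)^{(s+4)/2}}\,dy+\lambda t^q,\label{V}\\
\bar p(x,t)=p_0(x)+2\bar V(x,t)+2\int_0^t\bar V(x,r)\frac{dr}r,\label{p}\\
\Delta p_0=c'(3\beta-\kappa)|\nabla^2b|^2.\label{p0}
\end{gather}
Here $b_x$ is the first order Taylor polynomial of $b$ at $x$, and $c,c'>0$.
\end{lemma}

\begin{proof}
By \eqref{key}, $\Delta P_j/\eps_j^2$ is locally bounded. This gives the
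convergence to $p$. Once $V$ is constructed, \eqref{key} also gives
$\mathcal Lp=\kappa V$. All estimates below are locally uniform in $\{t>0\}$.

\smallskip\noindent{\bf Step 1: Choice of the plane.}
Let $e_1,\dots,e_{k+1}$ be an orthonormal basis of $(\R^d)^\perp$. The affine
functions $\ell_{e_i}$ associated with $\sigma_j$ converge to
$y\mapsto e_i\cdot y$. After rigid motions that tend to the identity, their
common zero set is $\R^d$. The bound on $W_j(e_i)$ then gives
\begin{equation}\label{L2}
\int|y''|^2(1+|y|)^{-s-4}d\sigma_j\lesssim\eps_j^2.
\end{equation}
Along a subsequence, $y''\sigma_j/\eps_j\rightharpoonup b\,\nu$, with
$\int|b|^2(1+|y|)^{-s-4}d\nu<\infty$.

\smallskip\noindent{\bf Step 2: First order.}
By \eqref{L2} and the bound on $W_j(X)$, the affine function $\ell_X(y',0)$ is
$O(\eps_j)$ in $L^2(\sigma_j|_{B_1})$. So $\nabla_xD_j=O(\eps_j)$, and
$|\nabla_zD_j|=1+O(\eps_j^2)$. By \eqref{L2} and the Cauchy--Schwarz inequality,
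$\bar y''/\eps_j\to\varphi_t*b(x)$, where $\varphi_t$ is the approximate
identity proportional to $K_2(\cdot,z)$. The $z$-component of \eqref{bary} gives
\[
D_j=|z-\bar y''|+O(\eps_j^2)=t-e\cdot\bar y''+O(\eps_j^2).
\]
Put $X^*=(x,-z)$. Uniformly for $y\in E_j$,
\begin{equation}\label{reflect}
K_2(X-y)-K_2(X^*-y)=(2(s+2)+o(1))\,z\cdot y''\,K_4(X-y).
\end{equation}
Hence $\bar y''(X)-\bar y''(X^*)=O(\eps_j^2)$. It follows that
\[
D_j=t+\eps_jv_j+\eps_j^2w_j,
\]
where $v_j$ is odd in $z$, $w_j$ is even, and both are bounded. They are also
bounded in $C^\infty_{loc}$, by interior estimates for the odd and even parts of
the harmonic function $D_j^{1-k}-t^{1-k}$ (or $\ln(D_j/t)$ if $k=1$).

Extract limits $v=-e\cdot(\varphi_t*b)$ and $w$. Since
$P_j=1+2\eps_j\partial_tv_j+O(\eps_j^2)$, we have $\partial_tv=0$. So
$v=-e\cdot b(x)$. As $t^{-k}v$ and $t^{-k-1}z$ are harmonic, $b$ is harmonic.
Its integrability makes it a polynomial.

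\smallskip\noindent{\bf Step 3: Proof of \eqref{V}.}
By Step 2,
\[
\ell_X(y)=e\cdot(y''-\eps_jb_x(y'))+O(\eps_j)|y''|+o(\eps_j)(1+|y|),
\]
and so
\begin{equation}\label{Wj}
W_j(X)=\frac{s(s+2)}\beta t^q\int\big(e\cdot(y''-\eps_jb_x(y'))\big)^2
K_4(X-y)\,d\sigma_j+o(\eps_j^2).
\end{equation}
After division by $\eps_j^2$ the main term is equicontinuous, which gives the
limit $V$. Along a subsequence, $|y''|^2\sigma_j/\eps_j^2$ converges weakly to
$|b|^2\nu+\xi$ for a measure $\xi\ge0$ on $\R^d$, and part of the mass in
\eqref{L2} may escape to infinity. Averaging \eqref{Wj} in $e$, we obtain
\eqref{V} with an additional positive multiple of $t^qK_4*\xi$. The mass at
infinity accounts for $\lambda$. The bound $V\lesssim t^\mu$ gives
$\xi(B(x,t))\lesssim t^{d+2}$, so $\xi=0$.

\smallskip\noindent{\bf Step 4: Proof of \eqref{p}.}
Fix $x$. Apply a rigid motion of size $O(\eps_j)$ that takes the graph of
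$\eps_jb_x$ to $\R^d$. This preserves \eqref{L2}, $p$ and $V$, and replaces $b$
by $b-b_x$. So we may assume that $v$ and $\nabla v$ vanish at all points
$(x,z)$. By \eqref{bary},
\[
D_j^{-q}(tP_j-D_j\partial_tD_j)=\frac s\beta\int e\cdot y''\,K_2(X-y)\,d\sigma_j.
\]
Take the mean in $e$. The terms that are linear in $v_j$ cancel, and the
left-hand side becomes
$\eps_j^2t^{-q}(t\partial_t\bar w-\bar w)+o(\eps_j^2)$. By \eqref{reflect} and
\eqref{Wj}, the right-hand side becomes $\eps_j^2t^{1-q}\bar V+o(\eps_j^2)$.
Thus $\partial_t(\bar w/t)=\bar V/t$. Moreover
$\bar p=2\partial_t\bar w=2\bar w/t+2\bar V$. Integrating from $t=0$ gives
\eqref{p}.

\smallskip\noindent{\bf Step 5: Proof of \eqref{p0}.}
Expand $b-b_x$ in homogeneous harmonic polynomials centered at $x$. By
orthogonality, $\bar V=\sum_{i\ge2}t^{2i-2}S_i(x)+\lambda t^q$, where the sum is
finite, the $S_i$ are polynomials, and $S_2$ is a positive multiple of
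$|\nabla^2b|^2$. By \eqref{p}, $\bar p$ equals $p_0+3t^2S_2$ plus higher powers
of $t$. Insert this in $\mathcal L\bar p=\kappa\bar V$, divide by $t^2$, and let
$t\to0$. We get
$\Delta p_0=(\kappa+6a-12)S_2=2(3\beta-\kappa)S_2$.
\end{proof}

\subsection{An extremal boundary point}
Suppose that $\E(x,r)\le\eps_0$, and let $y\in E\cap\overline B(x,r)$. By
\eqref{decay}, the nearly optimal flat measures at $(y,\rho)$ converge at a
H\"older rate as $\rho\to0$. With Lemma \ref{Lnorm}(d), this has three
consequences.
\begin{itemize}
\item $E$ has a tangent plane at $y$, uniformly in $y$, and the plane depends
continuously on $y$.
\item $P$ extends to a function on $B(x,r/2)$ whose $C^\mu$ seminorm is at most
$Cr^{-\mu}\E(x,r)$.
\item $\mathcal X:=D|\nabla P|+W\le C(\delta/r)^\mu$ in $B(x,r/2)\setminus E$.
\end{itemize}

Call $y\in E$ \emph{regular} if $\E(y,\rho)\to0$ as $\rho\to0$. Regular points
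exist by Lemma \ref{Ltangent}. Let $M$ be the supremum of $P$ over them. If
$\kappa\ge0$, then $P\le M$ in all of $\R^n\setminus E$. Indeed, if $X_j$ is as
in Lemma \ref{Ltangent} and $y_j\in E$ is a nearest point, then
$\E(y_j,3\delta(X_j))\to0$. So $y_j$ is regular and $P(X_j)-P(y_j)\to0$.

Assume for contradiction that $\sigma$ is not flat. Take regular points $x_j$
with $P(x_j)\to M$. We have $\E(x_j,r)>\eps_0$ for large $r$, since otherwise
\eqref{decay} would give $\E(x_j,1)=0$. Choose $r_j$ with
$\E(x_j,r_j)=\eps_0/2$, and replace $\sigma$ by a limit of $\sigma_{x_j,r_j}$.
The new measure has $\E(0,1)=\eps_0/2$. So it is not flat, and the three
consequences above hold with $(x,r)=(0,1)$. After a rotation and a
multiplication of $\sigma$ by a constant, the tangent plane at $0$ is $\R^d$ and
\begin{equation}\label{max}
P(0)=1,\qquad P\le1\text{ on }E\cap B_{1/2},\qquad
P\le1\text{ off $E$ if }\kappa\ge0.
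\end{equation}

\subsection{The blow-up}
For $r\le1/2$, let
\[
\Lambda(r)=\sup_{X\in B_r\setminus E}\mathcal X(X)\,(r/\delta(X))^\mu\le Cr^\mu.
\]
By Fatou's lemma and Lemma \ref{Lplane},
\[
\liminf_{r\to0}r^{-q}\sum_iW(re_i)\ge c\int|y''|^2|y|^{-s-4}d\sigma>0.
\]
So $\Lambda(r)\gtrsim r^q$. Fix $q'>q$. If $\kappa<0$, then $a>q$, and we also
require $q'<a$. Since $r^{-q'}\Lambda(r)\to\infty$, there are $r_j\to0$ such
that
\[
\Lambda(\rho r_j)\le2\rho^{q'}\Lambda(r_j)\qquad
\text{for }1\le\rho\le1/(2r_j).
\]
Choose $X_j\in B_{r_j}$ that realizes at least half of $\Lambda(r_j)$. After
passing to a subsequence, we are in one of two cases.

\smallskip\noindent{\bf Case 1: $\delta(X_j)\approx r_j$.}
Rescale at $(0,r_j)$ and put $\eps_j^2=\Lambda(r_j)$. For each $\rho\ge1$ and
large $j$, we have $\mathcal X_j\le2\eps_j^2\rho^{q'-\mu}\delta_j^\mu$ in
$B_\rho$.

\smallskip\noindent{\bf Case 2: $\delta(X_j)/r_j\to0$.}
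Rescale at $(y_j,\delta(X_j))$, where $y_j\in E$ is nearest to $X_j$. Multiply
the measure by a constant, which tends to $1$, so that $P_j(0)=1$. Put
$\eps_j^2=\mathcal X(X_j)$. Since $\Lambda(2r_j)\lesssim\Lambda(r_j)$, we have
$\mathcal X_j\le C\eps_j^2\delta_j^\mu$ in $B_\rho$ for large $j$, with $C$
independent of $\rho$.

\smallskip
In both cases $\eps_j\to0$ and $\sigma_j\rightharpoonup\nu$. For
$y\in E_j\cap B_\rho$, a unit vector $e\perp\R^d$, $t<\rho$ and large $j$, we
have $\delta_j(y+te)\ge t/2$. Integrating along this segment gives
\begin{equation}\label{ray}
|P_j(y+te)-P_j(y)|\le C_\rho\eps_j^2t^\mu.
\end{equation}
Taking $y=0$, we see that the first part of Lemma \ref{Lsecond} applies. In
$B_\rho$, the limits satisfy $t|\nabla p|+V\lesssim\rho^{q'-\mu}t^\mu$ in Case
1, and $t|\nabla p|+V\lesssim t^\mu$ in Case 2. Together with \eqref{ray}, this
shows that $p$ is continuous on $\R^n$ and that $p(0)=0$. So the second part of
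the lemma applies as well. By the choice of $X_j$,
\begin{equation}\label{nontriv}
t|\nabla p|+V\not\equiv0.
\end{equation}

We shall use the following Liouville property: if $p$ is continuous,
$\mathcal Lp=0$ in $\{t>0\}$, $p_0=0$, and $|p|\lesssim(1+|X|)^{a'}$ for some
$0<a'<a$, then $p=0$. To see this, take $a'<a''<a$. The extension
\[
\Psi(x,t)=\int_{\R^d}\frac{t^a(1+|y|)^{a''}}{(t^2+|x-y|^2)^{(d+a)/2}}\,dy
\]
by the kernel of \cite{CS} satisfies $\mathcal L\Psi=0$ and
$\Psi\gtrsim(1+|X|)^{a''}$. The maximum principle gives $|p|\le\eta\Psi$ for
every $\eta>0$.

\smallskip\noindent\emph{Case 1 with $\kappa\ge0$.}
By \eqref{max}, $p\le0$. Then \eqref{p} gives $\bar V(0,t)=0$. By \eqref{V}, $b$
is affine and $\lambda=0$, so $V=0$. By \eqref{p0}, $p_0$ is harmonic. It has a
maximum at $0$, so $p_0=0$. Hence $\bar p=0$ by \eqref{p}, and $p=0$.

\smallskip\noindent\emph{Case 1 with $\kappa<0$.}
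By \eqref{max} and \eqref{ray}, $p_0\le0=p_0(0)$. By \eqref{p0}, $p_0$ is
subharmonic. So $p_0=0$ and $b$ is affine. Thus $\bar V=\lambda t^q$ and
$\bar p=2\lambda(1+1/q)t^q$. Since $\mathcal Lt^q=\frac12\kappa qt^q$, the
equation $\mathcal L\bar p=\kappa\bar V$ gives $\kappa q\lambda=0$. So $V=0$,
and the Liouville property with $a'=q'$ gives $p=0$.

\smallskip\noindent\emph{Case 2.}
Since $\bar V\lesssim t^\mu$ for large $t$, \eqref{V} forces $b$ to be affine
and $\lambda=0$. So $V=0$. The function $p_0$ is harmonic and $O(|x|^\mu)$,
hence $p_0=0$. As $\mu\le1/2<a$, the Liouville property gives $p=0$.

\smallskip
Each case contradicts \eqref{nontriv}. So $\sigma$ is flat, and Theorem
\ref{Main3} is proved.\qed

\end{document}
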